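\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\F{\mathcal F}
\def\J{\mathcal J}
\def\one{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Renormalised reflected BSDEs and optimal control and stopping\\ for log-correlated obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study reflected BSDEs whose obstacle is a log-correlated distribution in time, such as the planar stochastic heat equation observed at a point. When a diverging constant is subtracted from the regularised obstacle, the solutions converge. In the limit equation the reflection becomes an exponential term integrated against critical Gaussian multiplicative chaos. We deduce a renormalised solution of an infinite dimensional obstacle problem, and we show that the associated control and stopping problems converge to a randomised stopping problem with an entropy reward.
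\end{abstract}

\section{Introduction}

Since Pardoux and Peng \cite{PaPe}, backward stochastic differential equations (BSDEs) have been used to solve semilinear parabolic equations. El Karoui et al.\ \cite{EK} added a reflecting barrier and thereby treated obstacle problems and optimal stopping. For state equations in a Hilbert space, the first theory is developed in \cite{FuTe}. The second is due to Fuhrman, Masiero and Tessitore \cite{FMT}, who identify the value function as the minimal mild supersolution of the obstacle problem. They use an inequality because the reflection term is not given by a formula in terms of the solution.

These results require the obstacle to have a value at each time. For systems driven by space-time white noise in two space dimensions, this excludes the simplest reward: the value of the field at a point. That quantity is only a distribution in time, with logarithmic covariance. The same singularity appears for fractional Brownian motion at Hurst index zero, and the stopping value of fractional Brownian motion is known to diverge as the index tends to zero \cite{BHRS}. We ask whether such an obstacle problem can be renormalised, as singular stochastic PDEs can, and which equation then replaces it.

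We answer both questions for a class of scale invariant Gaussian obstacles that contains these two examples. Let $\Psi^n$ be the obstacle regularised at time scale $e^{-n}$, normalised to have variance $n+O(1)$, and put
\begin{equation}\label{mn}
\gamma=\sqrt2,\qquad b_n=\frac{3}{2\gamma}\log n,\qquad m_n=\gamma n-b_n .
\end{equation}
Our main result, Theorem \ref{main}, states that the solution of the reflected BSDE with Lipschitz generator $\psi$ and obstacle $\Psi^n_t-m_n+h_t$ converges, as $n\to\infty$, to the unique solution of
\begin{equation}\label{limit}
\left\{\begin{array}{l}
-dY_t=\psi(t,Y_t,Z_t)\,dt+dK_t-Z_t\,dW_t,\qquad t\in[0,T],\\[2pt]
Y_T=\xi,\\[2pt]
K_t=c_*\int_0^t e^{\gamma(h_s-Y_s)}\,\mu(ds).
\end{array}\right.
\end{equation}
Here $\mu$ is the critical multiplicative chaos of the obstacle, a random measure singular with respect to Lebesgue measure. The regularisation enters only through the constant $c_*\in(0,\infty)$.

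Thus the constraint disappears, and the reflection term becomes an explicit function of the solution. In the Markovian case the mild inequality of \cite{FMT} turns into an identity. The optimal stopping times converge to a time that is no longer determined by the noise: given the noise, its cumulative hazard is $\gamma K$. The limit problem is an entropy-regularised stopping problem of the kind introduced in \cite{Do} for reinforcement learning, with clock $\mu$ and temperature $1/\gamma$. We also prove that $\sup_\tau\E\Psi^n_\tau-m_n$ converges, which is the analogue for optimal stopping of Bramson's theorem on the maximum \cite{Br}.

The closest earlier results that we know are those of K\"uhne and R\"uschendorf \cite{KR1,KR2}. They consider sequences whose extremes converge to a Poisson or Poisson cluster process, and obtain an ordinary differential equation for the limiting value. In our setting all time scales are correlated, the limiting intensity is random and singular, and the stopper learns it progressively. The replacement of a constraint by a lower order term is also familiar from homogenisation \cite{CiMu,CaMe}. For the maximum of log-correlated fields, the roles of $m_n$ and $\mu$ are well known \cite{Br,LS,Ma,BDZ,DRZ}. Those limit theorems do not determine the stopping problem, because a stopper cannot in general catch the top of a peak.

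From that literature we use two a priori tail bounds \cite{Ac,DRZ}, and the strategy of \cite{BDZ}: first find the tail asymptotics for the fine scales, then sum over the coarse ones. The main new step is Proposition \ref{tail}. We show that the value of stopping above a high level solves a discrete heat equation up to a localised error, and we read off its asymptotics from Duhamel's formula. This requires no description of the optimal rule inside a peak. The method gives neither a closed form for $c_*$ nor a rate of convergence.

Section 2 contains the convergence theorem and its proof. Section 3 treats the obstacle problem for the planar stochastic heat equation, and Section 4 the control and stopping problem.

\section{Reflected BSDEs}

Let $W$ be a cylindrical Wiener process in a real separable Hilbert space $\Xi$, and let $(\F_t)$ be its augmented natural filtration. We identify $\Xi$ with its dual. We denote by $\mathcal S^2$ the space of continuous adapted real processes whose supremum norm on $[0,T]$ is square integrable, and by $\mathcal H^2$ the space of predictable processes in $L^2(\Omega\times[0,T];\Xi)$. The parameter $n\ge1$ is real.

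\begin{hypothesis}\label{hk}
There are a group $(\mathcal U_a)_{a\in\R}$ of unitary operators on $\Xi$ and $C^1$ maps $\kappa:(0,\infty)\to\Xi$ and $\kappa_0:[0,\infty)\to\Xi$ such that $|\kappa(1)|=1$ and
\[
\kappa(r)=e^{a/2}\mathcal U_a\kappa(e^ar)\quad(a\in\R,\ r>0),\qquad
|\kappa_0(r)-\kappa(r)|+r|\kappa_0'(r)-\kappa'(r)|\le C/r\quad(r\ge1).
\]
\end{hypothesis}

We set
\[
\kappa_n(r)=e^{n/2}\mathcal U_n\kappa_0(e^nr),\qquad \Psi^n_t=\int_0^t\kappa_n(t-s)\,dW_s .
\]
For all $r>0$ we then have $|\kappa(r)|=r^{-1/2}$, $|\kappa'(r)|\le Cr^{-3/2}$, and
\begin{equation}\label{ker}
\begin{gathered}
|\kappa_n(r)|\le C(r+e^{-n})^{-1/2},\qquad |\kappa_n'(r)|\le C(r+e^{-n})^{-3/2},\\
|\kappa_n(r)-\kappa(r)|+r|\kappa_n'(r)-\kappa'(r)|\le Ce^{-n/2}/r .
\end{gathered}
\end{equation}
The two main examples are the following.
\begin{enumerate}
\item $\Xi=\R$, $\kappa(r)=r^{-1/2}$ and $\kappa_n(r)=(r+e^{-n})^{-1/2}$. This is Riemann--Liouville fractional Brownian motion with Hurst index zero.
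\item $\Xi=L^2(\R^2)$, $\mathcal U_af=e^{a/2}f(e^{a/2}\cdot)$, $\kappa(r)=\sqrt{8\pi}\,e^{r\Delta}\delta_0$ and $\kappa_n(r)=\sqrt{8\pi}\,e^{r\Delta}\rho_n$. Here $\rho\in C_c^\infty(\R^2)$ has integral one and $\rho_n=e^n\rho(e^{n/2}\cdot)$. This is the planar stochastic heat equation averaged around the origin.
\end{enumerate}

To define the chaos, put for $k\ge0$
\[
\Gamma^k_t=\int_0^{(t-e^{-k})^+}\kappa(t-s)\,dW_s,\qquad B^k_t=\gamma k-\Gamma^k_t,\qquad \nu_k(dt)=e^{k-\gamma B^k_t}\,dt .
\]

\begin{proposition}\label{chaos}
There is a random measure $\mu$ without atoms such that, as $k\to\infty$,
\[
\int_0^t(B^k_s)^+\,\nu_k(ds)\longrightarrow\mu([0,t])\quad\text{uniformly on $[0,T]$, in probability.}
\]
Almost surely $\mu$ is singular and $\mu([0,t])>0$ for $t>0$. Moreover $\E\log^2(1+\mu([0,T]))<\infty$, and $\sqrt k\,\nu_k([0,T])$ is bounded in probability.
\end{proposition}

This is the critical chaos of \cite{DRSV}. Our approximations are not measure-valued martingales as theirs are, so we give a proof in Section \ref{sec-chaos}.

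\begin{hypothesis}\label{hd}
The final datum $\xi$ belongs to $L^2(\F_T)$. The generator $\psi(t,y,z)$ is predictable and uniformly Lipschitz in $(y,z)\in\R\times\Xi$, and $\E\int_0^T\psi(t,0,0)^2dt<\infty$. The processes $h^n$ converge to $h$ in $\mathcal S^2$.
\end{hypothesis}

We consider the reflected BSDE
\begin{equation}\label{rbsde}
\left\{\begin{array}{l}
-dY^n_t=\psi(t,Y^n_t,Z^n_t)\,dt+dK^n_t-Z^n_t\,dW_t,\qquad t\in[0,T],\\[2pt]
Y^n_T=\xi\vee S^n_T,\\[2pt]
Y^n_t\ge S^n_t:=\Psi^n_t-m_n+h^n_t,\qquad \int_0^T(Y^n_t-S^n_t)\,dK^n_t=0,
\end{array}\right.
\end{equation}
where $K^n$ is nondecreasing and $K^n_0=0$. By \cite{EK} (see \cite{FMT} for cylindrical noise) it has a unique solution in $\mathcal S^2\times\mathcal H^2\times\mathcal S^2$, whose squared norm is at most
\begin{equation}\label{apriori}
C\,\E\Big[\xi^2+\int_0^T\psi(t,0,0)^2dt+\sup_t\big((S^n_t)^+\big)^2\Big].
\end{equation}
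If $\psi$ does not depend on $(y,z)$, then $Y^n$ is the value process of the stopping problem with running reward $\psi$, stopping reward $S^n$ and final reward $Y^n_T$.

\begin{theorem}\label{main}
Assume Hypothesis \ref{hk}. There is $c_*\in(0,\infty)$, depending only on the kernels, such that the following holds for every $T$ and all data satisfying Hypothesis \ref{hd}.
\begin{enumerate}
\item[(i)] Equation \eqref{limit} has a unique solution $(Y,Z)\in\mathcal S^2\times\mathcal H^2$.
\item[(ii)] For $t\in[0,T]$ and $1\le p<2$, we have $Y^n_t\to Y_t$ in $L^p(\Omega)$, $Z^n\to Z$ in $L^p(\Omega\times[0,T];\Xi)$, and $K^n_t\to K_t$ weakly in $L^2(\Omega)$.
\item[(iii)] Let $\tau^n=\inf\{t:Y^n_t=S^n_t\}\wedge T$. For every bounded $\F_T$-measurable $\Theta$ and every $g\in C([0,T])$,
\[
\E[\Theta\, g(\tau^n)]\longrightarrow\E\Big[\Theta\Big(\int_0^Tg(t)\,\gamma e^{-\gamma K_t}\,dK_t+g(T)e^{-\gamma K_T}\Big)\Big].
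\]
\end{enumerate}
\end{theorem}

Replacing $m_n$ by $m_n+\gamma^{-1}\log c_*$ replaces $c_*$ by $1$ in \eqref{limit}. The limit is then independent of the regularisation $\kappa_0$.

\begin{corollary}\label{bramson}
There is $a_*\in\R$ such that the supremum over stopping times satisfies
\[
\sup_{\tau\le T}\E\Psi^n_\tau=\sqrt2\,n-\frac3{2\sqrt2}\log n+\sqrt2\log T+a_*+o(1).
\]
\end{corollary}

It suffices to prove these statements for $T=1$. Indeed, in terms of the rescaled Wiener process $T^{-1/2}\mathcal U_{\log T}W_{Tt}$, the processes $\Psi^n_{Tt}$ and $\Gamma^k_{Tt}$ become $\Psi^{n+\log T}_t$ and $\Gamma^{k+\log T}_t$. The chaos is multiplied by $T^2$. This is consistent with \eqref{limit}, since $m_{n+\log T}-m_n\to\gamma\log T$ and $\gamma^2=2$.

From now on $T=1$. The letters $C,c$ denote positive constants that may change from line to line. A family of nonnegative variables is called \emph{sub-Gaussian} if its tails are bounded by $Ce^{-cx^2}$ uniformly in all parameters.

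\subsection{Estimates on the maximum}

In this subsection and the next we extend $W$ and the filtration to negative times. Adding independent information does not change Snell envelopes. For $0\le k\le n$ define the stationary processes
\[
\Phi^{k,n}_t=\int_{t-e^{-k}}^t\kappa_n(t-s)\,dW_s,\qquad \Phi^n=\Phi^{0,n},\qquad
\widetilde\Gamma^k_t=\int_{t-1}^{t-e^{-k}}\kappa(t-s)\,dW_s .
\]
By scaling, $(\Phi^{k,n}_{e^{-k}t})_t$ together with its filtration is a copy of $\Phi^{n-k}$. We write $M_n(I)=\max_I\Phi^n-m_n$.

We use two standard facts.
\begin{enumerate}
\item[(G1)] If a centred Gaussian process $G$ on an interval of length $\ell$ satisfies $\E(G_t-G_s)^2\le Ca^2|t-s|/\ell$, then its oscillation divided by $a$ is sub-Gaussian. This follows from the Dudley and Borell inequalities. By \eqref{ker}, for integrals of $\kappa$ or $\kappa_n$ as above that involve only lags at least $d$, we have $\E(G_t-G_s)^2\le C|t-s|/d$ when $|t-s|\le2d$.
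\item[(G2)] If $P$ and $Q$ are independent continuous processes on a compact interval and $P$ is centred Gaussian, then $\P(\max Q>x)\le2\P(\max(P+Q)>x)$. To see this, evaluate $P$ at a maximiser of $Q$.
\end{enumerate}

\begin{lemma}\label{max}
The following bounds hold uniformly in $n\ge1$.
\begin{enumerate}
\item[(a)] $\P(M_n([0,1])>z)\le C(1+z)e^{-\gamma z-cz^2/n}$ for $z\ge0$. The same holds with $\Psi^n$ or $\Gamma^n$ in place of $\Phi^n$.
\item[(b)] $\P(M_n([0,\eta])>z)\le C\eta\,(1+z^++\log(1/\eta))\,e^{-\gamma z}$ for $z\in\R$ and $e^{-n/2}\le\eta\le1$.
\item[(c)] $\E\big[(M_n([0,1])-z)^+;\,M_n([-r,1-r])>z\big]\le Ce^{-\gamma z-c|z|}$ for $z\in\R$ and $r\ge1$.
\item[(d)] $\P(M_n([0,1])<-z)\le Ce^{-cz}$ for $z\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For bounded $n$ all the bounds follow from Borell's inequality, so let $n$ be large. Let $\Phi$ be $\Phi^n$ or $\widetilde\Gamma^n$. By \eqref{ker},
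\[
|\Cov(\Phi_0,\Phi_t)+\log(t\vee e^{-n})|\le C\quad(0\le t\le1),\qquad \E(\Phi_t-\Phi_0)^2\le Ce^nt\quad(0\le t\le e^{-n}).
\]
For the first bound, note that lags $r\le t\vee e^{-n}$ contribute $O(1)$, while for larger lags $\langle\kappa_n(r),\kappa_n(r+t)\rangle=r^{-1}+O(tr^{-2}+e^{-n/2}r^{-3/2})$. Under these two conditions, \cite[Theorem 1.1]{Ac} gives $\P(|\max_{[0,1]}\Phi-m_n|\ge z)\le Ce^{-cz}$. This proves (d).

(a) We use \cite[Proposition 1.1]{DRZ}. It states that if $(\varphi_i)_{1\le i\le N}$ is centred Gaussian, with a common variance at most $\log N+C$ and with $\E(\varphi_i-\varphi_j)^2\le2\log|i-j|+C$ for $i\ne j$, then
\[
\P\big(\max_i\varphi_i>m_{\log N}+z\big)\le C(1+z)e^{-\gamma z-cz^2/\log N},\qquad z\ge0 .
\]
We pass to continuous time by a comparison as in \cite{Ac}. By stationarity it suffices to consider $[0,1/L]$, with $L$ a large constant. Cover this interval by $N=\lceil e^n/L\rceil$ consecutive cells of length $e^{-n}$. Let $(G_i)$ be centred Gaussian with covariance $\int_0^{\log N}\exp(-e^u|i-j|/N)\,du$. For $i\ne j$ this is within $1$ of $\log(N/|i-j|)$.

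On the $i$th cell put $\Phi'_t=G_i+O^i_t$. The $O^i$ are centred Gaussian processes, independent of each other and of $G$, with covariance $a\exp(-e^n|t-s|)$, where $a=\Var\Phi_0-\log N=\log L+O(1)$. For large $L$, the process $\Phi'$ has the same variance as $\Phi$ and smaller covariances. By Slepian's lemma we may replace $\Phi$ by $\Phi'$.

The maximum of $O^i$ on its cell is stochastically dominated by $C_0(1+|N_i|)$, with $N_i$ independent standard Gaussian variables. Conditioning on everything except the signs of the $N_i$ gives
\[
\P\big(\max_i(G_i+C_0|N_i|)>x\big)\le2\P\big(\max_i(G_i+C_0N_i)>x\big).
\]
The quoted result applies to $\varphi_i=G_i+C_0N_i$. This proves (a) for $\Phi^n$ and $\widetilde\Gamma^n$, and (G2) transfers it to $\Psi^n$ and $\Gamma^n$.

(b) For $\eta\ge1/2$ use (a). Otherwise let $e^{-k}=2\eta$, and on $[0,\eta]$ write $\Phi^n=G+Q$ with $G_t=\E[\Phi^n_t|\F_{-\eta}]$. The process $Q$ is independent of $G$ and is a piece of a rescaled copy of $\Psi^{n-k}$. The oscillation $O$ of $G$ is sub-Gaussian, and $\Cov(G_0,G_t)=k+O(1)$. Since $k\le n/2$, we have $m_n-m_{n-k}=\gamma k+O(1)$. By (a) the probability is at most
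\[
C\,\E\big[(1+(z+\gamma k-G_0)^+)\,e^{-\gamma(z+\gamma k-G_0-O)}\big].
\]
Under the density $e^{\gamma G_0-\Var G_0}$, the process $G$ is shifted by $\gamma k+O(1)$. Hence this expression is at most $Ce^{-k}(1+z^++\sqrt k)e^{-\gamma z}$.

(c) If $z$ is below a fixed constant or above $n$, the bound follows from (a). Otherwise let $d=e^{-\alpha z}$, with $\alpha\le1/2$ small, and let $E=\{M_n([-r,1-r])>z\}\in\F_0$. On $[0,1]$ we have $\Phi^n=P+\Psi^n$, where $P_t=\E[\Phi^n_t|\F_0]$. For $t\ge d$ we have $\Var P_t\le C+\alpha z$, and the oscillation of $P$ on each interval $[t,2t]$ is sub-Gaussian. For small $\alpha$ and large $z$ it follows that
\[
\P\Big(\max_{[d,1]}P>z/2\Big)\le Cz\,e^{-cz^2/(1+\alpha z)}\le Ce^{-2z}.
\]
Since $\Psi^n$ is independent of $E$, (a) and (b) give
\begin{align*}
\P(M_n([0,1])>z,\,E)&\le\P(M_n([0,d])>z)+Ce^{-2z}+\P(E)\,\P\Big(\max_{[0,1]}\Psi^n>m_n+z/2\Big)\\
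&\le Ce^{-(\gamma+c)z}.
\end{align*}
The expectation in (c) is at most $z$ times this probability plus $\E(M_n([0,1])-2z)^+$. The last term is bounded by (a).
\end{proof}

\subsection{Stopping above a high level}

For $0\le\eta\le1$ and $z\in\R$ let
\[
v_n(\eta,z)=\sup_{0\le\tau\le\eta}\E(\Phi^n_\tau-m_n-z)^+,\qquad v_n(z)=v_n(1,z),
\]
where $\tau$ ranges over stopping times. By Lemma \ref{max}(a),
\begin{equation}\label{vb}
v_n(z)\le C(1+z)e^{-\gamma z}\quad(z\ge0),\qquad v_n(z)\le Ce^{-\gamma z-c|z|}\quad(z\notin[0,n/2]).
\end{equation}

\begin{lemma}\label{rec}
Let $z\in\R$.
\begin{enumerate}
\item[(a)] For $0\le\eta\le1$, we have $|v_n(\eta,z)-\eta v_n(z)|\le Ce^{-\gamma z-c|z|}$.
\item[(b)] Let $n\ge4$, $1\le s\le2$ and $z'=z+m_n-m_{n-s}-\widetilde\Gamma^s_0$. Then
\[
|v_n(z)-e^s\,\E v_{n-s}(z')|\le Ce^{-\gamma z-c|z|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By stationarity, $v_n(\cdot,z)$ is subadditive. Conversely, take stopping times in $[0,\eta]$ and in $[\eta,\eta+\eta']$, where $\eta+\eta'\le1$. Use the first if it yields a positive gain, and the second otherwise. By Lemma \ref{max}(c), this loses at most $\epsilon=Ce^{-\gamma z-c|z|}$ compared with the sum of the two expected gains.

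Hence $F(\eta)=v_n(\eta,z)-\eta v_n(z)$ is bounded, $F(1)=0$, and $|F(\eta+\eta')-F(\eta)-F(\eta')|\le\epsilon$. For $\eta\le1/2$ we get $|F(\eta)|\le(\|F\|_\infty+\epsilon)/2$. For $\eta\ge1/2$ we get $|F(\eta)|\le|F(1-\eta)|+\epsilon$. Therefore $\|F\|_\infty\le3\epsilon$.

(b) The variable $z'$ is Gaussian with mean $z+O(1)$ and variance $s$. In particular $\E e^{-\gamma z'-c|z'|}\le Ce^{-\gamma z-c|z|}$. If $z$ is below a fixed constant or above $n$, each of the two terms satisfies the claimed bound, by \eqref{vb}. In the second case we also use $\P(z'\le n/2)\le Ce^{-cz^2}$.

In the remaining range put $\eta=e^{-\alpha z}$, with $\alpha\le1/2$ small. We may assume $e^s\eta\le1$. On $[0,\eta]$ write
\[
\Phi^n_t=\widetilde\Gamma^s_0+\Phi^{s,n}_t+D_t,\qquad D^*=\max_{[0,\eta]}|D| .
\]
Since $e^{-n}\le\eta$, \eqref{ker} and (G1) show that $D^*/\sqrt\eta$ is sub-Gaussian. The variable $\widetilde\Gamma^s_0$ is $\F_{-e^{-s}}$-measurable, and $\Phi^{s,n}|_{[0,\eta]}$ is independent of this $\sigma$-field. So if $D$ is dropped, the value of the stopping problem becomes $\E v_{n-s}(e^s\eta,z')$.

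Dropping $D$ changes the payoff by at most $D^*$, and only on the event $\{M_n([0,\eta])>z-D^*\}$. By Lemma \ref{max}(b),
\begin{align*}
|v_n(\eta,z)-\E v_{n-s}(e^s\eta,z')|&\le\eta^{1/4}\P(M_n([0,\eta])>z-1)+\E[D^*;D^*>\eta^{1/4}]\\
&\le C\eta^{5/4}(1+z)e^{-\gamma z}.
\end{align*}
Apply (a) to both terms on the left and divide by $\eta$. The total error is at most $Ce^{-\gamma z}\big((1+z)\eta^{1/4}+\eta^{-1}e^{-cz}\big)$, where $c$ comes from (a). It remains to choose $\alpha<c$.
\end{proof}

\begin{proposition}\label{tail}
There are $c_*\ge0$ and $C$ such that, for every $z\ge0$,
\[
\limsup_{n\to\infty}|e^{\gamma z}v_n(z)-c_*z|\le C .
\]
\end{proposition}

\begin{proof}
Let $q_n(y)=e^{\gamma y}v_n(y+b_n)$, so that $e^{\gamma z}v_n(z)=n^{3/2}q_n(z-b_n)$. Let $g_t$ be the centred Gaussian density of variance $t$. After a Gaussian change of mean, Lemma \ref{rec}(b) reads
\begin{equation}\label{heat}
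|q_n(y)-g_s*q_{n-s}(y)|\le Cn^{-3/2}e^{-c|y+b_n|},\qquad1\le s\le2 .
\end{equation}
Put $r_3=q_3$, and $r_j=q_j-g_1*q_{j-1}$ for integers $j\ge4$. By \eqref{vb} and \eqref{heat},
\begin{equation}\label{rj}
|r_j(x)|\le Cj^{-3/2}e^{-c|x+b_j|}.
\end{equation}
For real $n\ge5$, one more application of \eqref{heat} gives, uniformly on $\R$,
\begin{equation}\label{duh}
q_n=\sum_{3\le j\le n-1}g_{n-j}*r_j+O(n^{-3/2}).
\end{equation}

We first show that the total mass of the errors vanishes:
\begin{equation}\label{mass}
\sum_{j\ge3}\int r_j(x)\,dx=0 .
\end{equation}
A related exact identity is used for the Fisher--KPP equation in \cite{BBD}. Evaluate \eqref{duh} at $-b_n$ and multiply by $\sqrt{2\pi n}$. The left side is $O(1/n)$, by \eqref{vb}. By \eqref{rj}, the terms with $j>n/2$ contribute $O(n^{-1/2})$. The remaining sum converges to the series in \eqref{mass}, by dominated convergence. This proves \eqref{mass}.

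Now fix $z\ge0$ and put $H_t(x)=g_t(z-x)-g_t(z+x)=-\int_{z-x}^{z+x}g_t'(w)\,dw$. Subtract the values of \eqref{duh} at $z-b_n$ and $-z-b_n$. Since $e^{-\gamma z}v_n(-z)\le C$, we obtain
\[
e^{\gamma z}v_n(z)=n^{3/2}\sum_{3\le j\le n-1}\int r_j(x)H_{n-j}(x+b_n)\,dx+O(1),
\]
with a remainder bounded independently of $z$.

We have $\sum_{j\le n-1}|g'_{n-j}(w)|\le C$ for all $w$, and hence $\sum_j|H_{n-j}(x)|\le C|x|$. For $j>n/2$ we also have $|r_j(x)|\le Cn^{-3/2}e^{-c|x+b_n|}$. These terms therefore contribute $O(1)$, again independently of $z$.

For $j\le n/2$, the integral formula for $H$ gives
\[
\Big|n^{3/2}H_{n-j}(x)-\sqrt{2/\pi}\,zx\Big|\le\frac{C_z}n\big(j|x|+|x|^4\big).
\]
By \eqref{rj}, the resulting errors sum to at most $C_zn^{-1/2}\log n$. The main term is
\[
\sqrt{2/\pi}\,z\sum_{j\le n/2}\int(x+b_n)\,r_j(x)\,dx .
\]
By \eqref{rj} and \eqref{mass}, $b_n\sum_{j\le n/2}\int r_j=O(n^{-1/2}\log n)$. The assertion follows with
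\[
c_*=\sqrt{2/\pi}\,\sum_{j\ge3}\int x\,r_j(x)\,dx .
\]
This series converges absolutely by \eqref{rj}, and $c_*\ge0$ because $v_n\ge0$.
\end{proof}

The strict positivity of $c_*$ is proved in Proposition \ref{comp}.

\subsection{The critical chaos and the limit equation}\label{sec-chaos}

We return to the original filtration, with $\F_a$ trivial for $a\le0$. The truncation and the Bessel change of measure in the next proof are the usual ones for the derivative martingale \cite{DRSV}.

\begin{proof}[Proof of Proposition \ref{chaos}]
\emph{Step 1: a barrier.} Choose a jointly continuous version of $B^u_t$. For $\beta\ge1$ let
\[
\Omega_\beta=\{B^u_t>-\beta\text{ for all }u\ge0,\ t\in[0,1]\}.
\]
Fix an integer $k\ge1$, and suppose that $B^u_t\le-\beta$ for some $(u,t)\in[k-1,k]\times[0,1]$. Choose such a pair with $t-e^{-u}$ minimal, and then with $u$ minimal. The time $t-e^{-u}$ is a stopping time. Given the past at that time, $\Gamma^k_t-\Gamma^u_t$ is centred Gaussian with variance $k-u\le1$. So $B^k_t\le B^u_t$ with conditional probability at least $c$. Lemma \ref{max}(a) now gives
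\[
\P(\Omega_\beta^c)\le C\sum_{k\ge1}\P\Big(\max_{[0,1]}\Gamma^k\ge m_k+b_k+\beta\Big)\le C\sum_{k\ge1}\frac{\beta+\log k}{k^{3/2}}\,e^{-\gamma\beta}\le Ce^{-\beta}.
\]

Let $u_t=\log(1/t)$. For fixed $t$, the process $(\Gamma^u_t)_{u\ge u_t}$ is a Brownian motion in the filtration $(\F_{t-e^{-u}})_u$. Under the probability density $t^{-1}e^{k-\gamma B^k_t}$, the process $(B^u_t)_{u_t\le u\le k}$ is a Brownian motion started at $\gamma u_t$. By the reflection principle, $\E[\nu_k([0,1]);\Omega_\beta]\le C\beta/\sqrt k$. This proves the assertion on $\nu_k$.

The same change of measure shows that
\[
f^u_t=(B^u_t+\beta)\,e^{u-\gamma B^u_t}\,\one_{\{B^v_t>-\beta\text{ for all }v\le u\}},\qquad u\ge u_t,
\]
is a martingale in $u$, with mean $t(\beta+\gamma u_t)\le\beta+1$. For $u<u_t$ we define $f^u_t$ to be this mean, and for $t>1$ we put $f^u_t=0$. Then
\begin{equation}\label{delay}
\E[f^l_t\,|\,\F_{t-e^{-k}}]=f^k_t,\qquad k\le l .
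\end{equation}

\emph{Step 2: short intervals carry little mass.} We claim that, for fixed $\beta$,
\begin{equation}\label{lind}
\epsilon_k:=\sup_{l\ge k}\int_0^1\E\Big[f^l_s\Big(1\wedge\int_s^{s+e^{-k}}f^l_t\,dt\Big)\Big]ds\longrightarrow0 .
\end{equation}
By dominated convergence we may fix $s>0$ and take $k\ge u_s$. Let $\Q$ be the probability with density proportional to $f^l_s$. Condition on $\F_s$ and use Jensen's inequality and \eqref{delay}. This replaces the inner integral by $\int_0^{e^{-k}}f^{u}_{s+r}\,dr$, where $u=u(r)=l\wedge\log(1/r)$. We have
\[
f^u_{s+r}\le C_\beta\,e^{u-B^u_s}e^{D_r},\qquad D_r=\Gamma^u_{s+r}-\Gamma^u_s=\int_0^sd_r(s-a)\,dW_a .
\]
Since $r\le e^{-u}$, the deterministic kernel $d_r$ satisfies $|d_r(e^{-v})|\le Ce^{v/2-|v-u|/2}$.

Under $\Q$, the process $R_v=B^v_s+\beta$, $u_s\le v\le l$, is a three-dimensional Bessel process. At time $a=s-e^{-v}$ with $v\le l$, the noise $W$ has drift $\kappa(e^{-v})(\gamma-1/R_v)$, and afterwards it has no drift. Thus $D_r$ is a centred Gaussian variable of bounded variance plus a term bounded by
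\[
C\int_{u_s}^le^{-|v-u|/2}(1+1/R_v)\,dv .
\]
The integral of $1/R$ over a unit interval is an increment of $R$ minus a Brownian increment, so it is sub-Gaussian. By convexity and the Cauchy--Schwarz inequality, $\E^{\Q}e^{D_r}\le C$.

The $\Q$-probability that $B^v_s\ge v^{1/4}$ for all $v\in[k,l]$ tends to $1$ as $k\to\infty$, uniformly in $l$, by the Dvoretzky--Erd\H os test. On this event the expectation of the inner integral is at most $C_\beta\int_0^{e^{-k}}e^{u-u^{1/4}}dr$. This tends to $0$ uniformly in $l\ge k$, which proves \eqref{lind}.

\emph{Step 3: convergence.} Let $\delta=e^{-k}$ and $X^l_i=\int_{i\delta}^{(i+1)\delta}f^l_t\,dt$. Since $\int_0^x(1\wedge y)\,dy\ge x(1\wedge x)/2$, we have
\[
\sum_i\E[X^l_i(1\wedge X^l_i)]\le2\epsilon_k,\qquad l\ge k .
\]
Let $d_i=X^l_i-X^k_i$. By \eqref{delay}, the $d_i$ with even index are martingale differences, and so are those with odd index. Split them according to whether $|d_i|\le1$, recentre, and apply Doob's inequality to the bounded parts. This gives
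\[
\E\max_j\Big|\sum_{i\le j}d_i\Big|+\E\max_i(X_i^l+X_i^k)\le C(\sqrt{\epsilon_k}+\epsilon_k).
\]
Hence $\int_0^\cdot f^k_t\,dt$ converges in $L^1(\Omega;C([0,1]))$ to the distribution function of a measure $\mu^\beta$, with $0<\E\mu^\beta([0,1])\le\beta+1$.

On $\Omega_\beta$, the measures $f^k_t\,dt$ and $(B^k_t)^+\nu_k(dt)$ differ in total variation by at most $\beta\nu_k([0,1])+C_\beta e^{-k}$. The stated convergence follows, with $\mu=\mu^\beta$ on $\Omega_\beta$. Also $\mu\ge\mu^\beta$ everywhere. Moreover
\[
\P(\mu([0,1])>x)\le(\beta+1)/x+Ce^{-\beta},
\]
and the choice $\beta=\log x$ gives the logarithmic moment.

By scaling, the positive number $\P(\mu([0,t])>0)$ does not depend on $t$. It equals $1$ by Blumenthal's law. Finally, let $\varrho_t$ be the adapted density of the absolutely continuous part of $\mu^\beta$. For rational $a$ and almost every $t>a$, \eqref{delay} gives $\E[\varrho_t|\F_a]\le f_t^{\log(1/(t-a))}$. The right side tends to $0$ as $a\uparrow t$, so $\varrho=0$.
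\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
The coefficient of $\mu$ in \eqref{limit} is nonincreasing in $Y$. Uniqueness therefore follows from It\^o's formula for the squared difference of two solutions.

For existence, let $(Y^0,Z^0)$ solve the BSDE without $K$, and put $A_t=c_*\int_0^te^{\gamma(h_s-Y^0_s)}\mu(ds)$. By Proposition \ref{chaos}, $\ell=\gamma^{-1}\log(1+A_1)$ is square integrable. For $N\ge1$, solve the BSDE with $dK$ replaced by
\[
dK^{(N)}_t=e^{-\gamma(Y^{(N)}_t-Y^0_t)^+}\,d(A_t\wedge N).
\]
The coefficient is bounded and Lipschitz, and the integrator is bounded. The usual existence and comparison arguments apply (see \cite{PaZh}), and they show that $\bar Y^{(N)}=Y^{(N)}-Y^0$ is nonnegative and nondecreasing in $N$.

Since $(y-\ell)^+e^{-\gamma y}\le e^{-\gamma\ell}$, we have the pathwise bound
\[
\int_0^1\bar Y^{(N)}_t\,dK^{(N)}_t\le\ell K^{(N)}_1+1 .
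\]
Let $\mathcal E_N=\|\bar Y^{(N)}\|^2_{\mathcal S^2}+\|Z^{(N)}-Z^0\|^2_{\mathcal H^2}$. It\^o's formula and the Gronwall and Burkholder inequalities give $\mathcal E_N\le C(1+\E[\ell K^{(N)}_1])$. The equation gives $\E(K^{(N)}_1)^2\le C\mathcal E_N$. So $\mathcal E_N$ is bounded, and $Y^*=\sup_{N,t}\bar Y^{(N)}_t$ belongs to $L^2$ by monotone convergence.

For $N'>N$, the two equations coincide until $A$ reaches $N$. The uniqueness estimate up to that time yields
\[
\|Y^{(N')}-Y^{(N)}\|_{\mathcal S^2}^2\le C\,\E[(Y^*)^2;A_1\ge N].
\]
Thus $Y^{(N)}$ converges in $\mathcal S^2$. By It\^o's formula and the bound on $K_1^{(N)}$, the processes $Z^{(N)}$ converge in $\mathcal H^2$. Dominated convergence with respect to $dA$ shows that the limit solves \eqref{limit}.
\end{proof}

\subsection{Convergence of the reflected equations}

We first show that, in the limit, the gain from stopping above an adapted level is compensated by the chaos.

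\begin{proposition}\label{comp}
Let $s\in[0,1)$, $\theta\in\mathcal S^2$ and $A_t=c_*\int_s^te^{-\gamma\theta_r}\mu(dr)$, and assume $\E A_1<\infty$. Put $G^n=\Psi^n-m_n-\theta$. Let $\widehat G^n_t=G^n_t$ for $t<1$ and $\widehat G^n_1=(G^n_1)^+$. Then
\begin{equation}\label{two}
\limsup_{n\to\infty}\sup_{s\le\tau\le1}\E[(G^n_\tau)^+-A_\tau]\le0\le\liminf_{n\to\infty}\sup_{s\le\tau\le1}\E[\widehat G^n_\tau-A_\tau].
\end{equation}
Moreover $c_*>0$.
\end{proposition}

\begin{proof}
Fix $L>0$. We write $o(1)$ for a quantity that vanishes when first $n\to\infty$ and then $k\to\infty$, uniformly in the stopping times involved.

\emph{Step 1: freezing the coarse scales.} Let $\delta=e^{-k}$. Divide $[s+2\delta,1]$ into intervals $I_j=[t_j,t_{j+1}]$ of equal length $\eta\delta$, with $k^{-2}\le\eta\le2k^{-2}$. Let $z_j$ be $B^k_{t_j}+\theta_{t_j-\delta}$ rounded to a multiple of $1/k$. Then $z_j$ is $\F_{t_j-\delta}$-measurable, while $\Phi^{k,n}|_{I_j}$ is independent of $\F_{t_j-\delta}$. For $t\in I_j$ write
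\[
G^n_t=\Phi^{k,n}_t-m_{n-k}-z_j+D_{j,t},\qquad D^*=\max_{j,t}|D_{j,t}| .
\]
Up to the rounding error,
\[
D_{j,t}=(\Gamma^k_t-\Gamma^k_{t_j})+(\theta_{t_j-\delta}-\theta_t)+\int_0^{t-\delta}(\kappa_n-\kappa)(t-r)\,dW_r+(b_n-b_{n-k}).
\]
By (G1), the expected maximum of the absolute value of the first term is at most $C\sqrt{\eta k}$. The second term is small by continuity of $\theta$. The last two vanish as $n\to\infty$. Thus $\E D^*=o(1)$.

The same bounds show that $\max_j\max_{t\in I_j}|z_j-B^k_t-\theta_t|\to0$ in probability as $k\to\infty$. Since $\eta=\int_{I_j}e^k\,dt$, Proposition \ref{chaos} implies that $\sqrt k\sum_j\eta e^{-\gamma z_j}$ is bounded in probability, and that
\begin{equation}\label{riem}
\sum_{t_j\le t}\eta z_j^+e^{-\gamma z_j}\longrightarrow\int_s^te^{-\gamma\theta_r}\mu(dr)\quad\text{uniformly in $t$, in probability.}
\end{equation}

\emph{Step 2: discarding exceptional intervals.} Call $j$ \emph{regular} if $z_j\ge k^{1/4}$ and $|z_j-z_i|\le k^{1/8}$ whenever $0<t_j-t_i\le2\delta$. We claim that
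\begin{equation}\label{irr}
\sum_{j\text{ not regular}}\eta\,(k^{1/4}+z_j^+)\,e^{-\gamma z_j}\longrightarrow0\quad\text{in probability.}
\end{equation}
The indices with $z_j<k^{1/4}$ contribute at most $2k^{1/4}\sum_j\eta e^{-\gamma z_j}$, which tends to $0$.

For the other indices we may work on an event where $\max|\theta|$ is bounded by a constant. For large $k$, the oscillation $O_j$ of $\Gamma^k$ on $[t_j-2\delta,t_j]\cap[2\delta,1]$ then exceeds $k^{1/8}/2$. Under the density $t_j^{-1}e^{k-\gamma B^k_{t_j}}$, the increments of $\Gamma^k$ on that interval are shifted by $O(1)$. So $O_j$ remains sub-Gaussian, while $B^k_{t_j}$ has mean and variance $O(k)$. Hence
\[
\E\big[\eta\,(k+|B^k_{t_j}|)\,e^{-\gamma B^k_{t_j}};\,O_j>k^{1/8}/2\big]\le C\eta\delta\,k\,e^{-ck^{1/4}} .
\]
Summing over $j$ proves \eqref{irr}.

Put $p_j=\eta z_je^{-\gamma z_j}$ for regular $j$, and $p_j=0$ otherwise. Let $\J$ be the set of regular $j$ with $\sum_{i\le j}p_i\le L$. Then $\{j\in\J\}\in\F_{t_j-\delta}$. By \eqref{riem}, \eqref{irr} and the continuity of the limit,
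\begin{equation}\label{sum}
\E\sup_{s\le t\le1}\Big|c_*\sum_{j\in\J,\ t_j-\delta\le t}p_j-A_t\wedge(c_*L)\Big|=o(1).
\end{equation}

Let $M_j=\max_{I_j}\Phi^{k,n}-m_{n-k}$. Let $\mathcal B$ be the event that $G^n$ is positive somewhere on $[s,s+2\delta]$, or that $M_j>z_j$ for some $j\notin\J$. The first possibility has probability $o(1)$, by (G2) and Lemma \ref{max}(b). That lemma also gives
\[
\P(M_j>z_j\,|\,\F_{t_j-\delta})\le C\eta\,(k^{1/4}+z_j^+)\,e^{-\gamma z_j}.
\]
The partial sums of the series in \eqref{irr} up to index $j$ are $\F_{t_j-\delta}$-measurable. We may therefore apply a union bound to the non-regular indices as long as these partial sums stay below a small constant. By \eqref{irr} this yields
\begin{equation}\label{bad}
\P(\mathcal B)\le\pi_L+o(1),\qquad \pi_L:=\P\Big(\int_s^1e^{-\gamma\theta_r}\mu(dr)\ge L\Big).
\end{equation}

\emph{Step 3: the gain in one interval.} For a stopping time $\tau_j$ with values in $I_j$, put
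\[
g_j=\one_{\{j\in\J\}}(\Phi^{k,n}_{\tau_j}-m_{n-k}-z_j)^+ .
\]
By independence and scaling,
\begin{equation}\label{cond}
\E[g_j\,|\,\F_{t_j-\delta}]\le\one_{\{j\in\J\}}\,v_{n-k}(\eta,z_j).
\end{equation}
Equality holds if we use an optimal time for each of the countably many values of $z_j$. By Lemma \ref{rec}(a), Proposition \ref{tail} and the reverse Fatou lemma,
\begin{align*}
\limsup_{n\to\infty}\E\sum_{j\in\J}|v_{n-k}(\eta,z_j)-c_*p_j|&\le C\,\E\sum_{j\in\J}\big(\eta e^{-\gamma z_j}+e^{-(\gamma+c)z_j}\big)\\
&\le CL\big(k^{-1/4}+k^2e^{-ck^{1/4}}\big).
\end{align*}
Combining this with \eqref{sum} and \eqref{cond}, we obtain for every stopping time $\tau\in[s,1]$
\begin{equation}\label{key}
\E\sum_j\one_{\{\tau\ge t_j-\delta\}}\,g_j\le\E[A_\tau\wedge(c_*L)]+o(1).
\end{equation}
When the $\tau_j$ are optimal, \eqref{key} holds with equality.

\emph{Step 4: the upper bound.} Given $\tau$, take $\tau_j=(\tau\vee t_j)\wedge t_{j+1}$. Then
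\[
(G^n_\tau)^+\le\sum_j\one_{\{\tau\ge t_j-\delta\}}\,g_j+D^*+\one_{\mathcal B}\max_t(G^n_t)^+ .
\]
The last maximum is bounded in $L^2$, by Lemma \ref{max}(a). So \eqref{bad} and \eqref{key} give $\E(G^n_\tau)^+\le\E A_\tau+C\sqrt{\pi_L}+o(1)$. Letting $L\to\infty$ proves the first inequality in \eqref{two}.

\emph{Step 5: the lower bound.} Choose the $\tau_j$ optimally. Let $\tau=\tau_j$ for the first $j$ with $g_j>0$, and $\tau=1$ if there is no such $j$. Write $i\prec j$ if $i<j$ and $t_{i+1}\ge t_j-\delta$. If $\tau\ge t_j-\delta$ and $g_i>0$ for some $i<j$, then the first such $i$ satisfies $i\prec j$. Hence
\[
\widehat G^n_\tau\ge\sum_j\one_{\{\tau\ge t_j-\delta\}}\,g_j-\sum_{i\prec j}g_j\one_{\{g_i>0\}}-D^* .
\]
If $i\prec j$ and $j\in\J$, then $z_j\ge z:=z_i-k^{1/8}$. Conditioning on $\F_{t_i-\delta}$ and applying Lemma \ref{max}(c) gives
\[
\E[g_j\one_{\{g_i>0\}}]\le\E\big[\one_{\{i\in\J\}}(M_j-z)^+\one_{\{M_i>z\}}\big]\le Ck^2e^{-ck^{1/4}}\,\E[p_i\one_{\{i\in\J\}}].
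\]
For each $i$ there are at most $2k^2$ indices $j$ with $i\prec j$. The double sum therefore has expectation at most $CLk^4e^{-ck^{1/4}}$. By the equality case of \eqref{key},
\[
\E[\widehat G^n_\tau-A_\tau]\ge-\E(A_1-c_*L)^+-o(1).
\]
Letting $L\to\infty$ proves the second inequality in \eqref{two}.

\emph{Step 6: positivity of $c_*$.} Suppose that $c_*=0$. Then \eqref{two} with constant $\theta$ gives $\sup_\tau\E(\Psi^n_\tau-m_n+y)^+\to0$ for every $y$. On $[1/2,1]$, the supremum of $|\Phi^n-\Psi^n|$ is bounded in probability. By Lemma \ref{max}(d) and stationarity, there is $y$ such that $\P(\max\Psi^n\ge m_n-y+1)\ge1/8$ for all large $n$. Stopping when this level is first reached gives a contradiction.
\end{proof}

We can now complete the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $(Y,Z,K)$ solve \eqref{limit}, and put $\bar\psi_t=\psi(t,Y_t,Z_t)$. Let $(\widetilde Y^n,\widetilde Z^n,\widetilde K^n)$ solve \eqref{rbsde} with generator $\bar\psi$. By \eqref{apriori} and Lemma \ref{max}(a), this triple and $(Y^n,Z^n,K^n)$ remain bounded in $\mathcal S^2\times\mathcal H^2\times\mathcal S^2$ as $n\to\infty$. Also $(S^n_1-\xi)^+\to0$ in probability.

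For $s<1$, apply Proposition \ref{comp} with $\theta=Y-h$, so that $A_t=K_t-K_s$. The stopping representation gives
\[
\widetilde Y^n_s-Y_s=\esssup_{s\le\tau\le1}\E[\widehat G^n_\tau-A_\tau\,|\,\F_s],
\]
up to an error bounded in $L^1$ by $\|h^n-h\|_{\mathcal S^2}$. The second inequality in \eqref{two} yields $\liminf\E(\widetilde Y^n_s-Y_s)\ge0$. In the first, use an optimal time on the event where the essential supremum is positive, and $\tau=s$ elsewhere. This yields $\E(\widetilde Y^n_s-Y_s)^+\to0$. Hence $\widetilde Y^n_s\to Y_s$ in $L^1$, and therefore in $L^p$ for $p<2$.

For $Z$ we use a truncation argument in the spirit of \cite{BM,Pe}. Given $\epsilon>0$, let $\varphi\in C^2(\R)$ be even, with $\varphi(0)=0$ and $\one_{[-\epsilon/2,\epsilon/2]}\le\varphi''\le\one_{[-\epsilon,\epsilon]}$. Then $|\varphi'|\le\epsilon$, and It\^o's formula for $\varphi(\widetilde Y^n-Y)$ gives
\begin{equation}\label{trunc}
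\E\int_0^1\one_{\{|\widetilde Y^n_t-Y_t|\le\epsilon/2\}}|\widetilde Z^n_t-Z_t|^2\,dt\le C\epsilon .
\end{equation}
So $\widetilde Z^n\to Z$ in measure, and hence in $L^p$ for $p<2$.

It follows that $e^n_t=\psi(t,\widetilde Y^n_t,\widetilde Z^n_t)-\bar\psi_t$ tends to $0$ in $L^p(\Omega\times[0,1])$. The processes $Y^n$ and $\widetilde Y^n$ have the same obstacle and the same final value, so $\operatorname{sgn}(Y^n-\widetilde Y^n)\,d(K^n-\widetilde K^n)\le0$. Apply Tanaka's formula and remove the term in $Z$ by a Girsanov transformation with bounded drift. For the resulting probability $\Q^n$,
\[
|Y^n_t-\widetilde Y^n_t|\le C\,\E^{\Q^n}\Big[\int_t^1|e^n_r|\,dr\,\Big|\,\F_t\Big].
\]
By H\"older's inequality, $\E|Y^n_t-\widetilde Y^n_t|^p\le C_p\E\int_0^1|e^n_r|^pdr\to0$ for $1<p<2$. Thus $Y^n_t\to Y_t$. Estimate \eqref{trunc} also holds for $(Y^n,Z^n)$, because the generators are bounded in $L^1$. Hence $Z^n\to Z$. The weak convergence of $K^n_t$ now follows from the equation.
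\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $\chi$ be a bounded continuous adapted process and let $a\in[-1,1]$. Let $Y^{[a]}$ solve \eqref{limit} with generator $\bar\psi$ and with $h+a\chi$ in place of $h$. By (ii), $Y^{[a]}$ is the limit of the value processes with obstacle $S^n+a\chi$. In particular $D=Y^{[a]}-Y$ satisfies $|D|\le|a|\,\|\chi\|_\infty$.

Up to a martingale differential,
\[
-dD=(e^{\gamma(a\chi-D)}-1)\,dK=\big(\gamma a\chi-\gamma D+O(a^2)\big)\,dK .
\]
Multiplying by $e^{-\gamma K}$ and integrating, we obtain
\[
Y^{[a]}_0-Y_0=a\,\E\int_0^1\chi_t\,\gamma e^{-\gamma K_t}\,dK_t+O(a^2).
\]
We have $K^n_{\tau^n}=0$, and $\psi(\cdot,Y^n,Z^n)\to\bar\psi$ in $L^1$. So in the problem with obstacle $S^n+a\chi$, the time $\tau^n$ earns $Y_0+a\E[\chi_{\tau^n};\tau^n<1]$ plus a term tending to $0$. Therefore
\[
\limsup_{n\to\infty}\,a\,\E[\chi_{\tau^n};\tau^n<1]\le Y^{[a]}_0-Y_0 .
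\]
Letting $a\to0$ from both sides gives $\E[\chi_{\tau^n};\tau^n<1]\to\E\int_0^1\chi_t\gamma e^{-\gamma K_t}dK_t$. It remains to take $\chi_t=(g(t)-g(1))\,\E[\Theta|\F_t]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bramson}]
Let $a_n(T,y)=\sup_{\tau\le T}\E[(\Psi^n_\tau-m_n)\vee(-y)]$. By Theorem \ref{main} with $\psi=h=0$ and $\xi=-y$, this has a limit as $n\to\infty$. As $y\to\infty$, the limit decreases to some $a(T)\in[-\infty,\infty)$. By scaling, $a(T)=a(1)+\gamma\log T$. Clearly $\limsup_n(\sup_{\tau\le1}\E\Psi^n_\tau-m_n)\le a(1)$.

For the lower bound fix $T<1$. Consider the disjoint intervals $J_k=[1-2e^{-k},1-e^{-k}]$ for integers $k_0\le k\le n/2$, where $k_0\ge2$ is chosen so that they lie in $[T,1]$. On $J_k$, the process $\Psi^n-\Phi^{k,n}$ has variance at most $k+C$ and sub-Gaussian oscillation. Since $m_{n-k}\ge m_n-\gamma k$, Lemma \ref{max}(d) gives
\[
\P\Big(\max_{J_k}\Psi^n<m_n-4k\Big)\le Ce^{-ck}.
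\]
Let $\sigma$ be the first $t$ such that, for some $k$, we have $t\in J_k$ and $\Psi^n_t\ge m_n-4k$. Put $\sigma=1$ if there is no such $t$; this has probability at most $Ce^{-cn}$. Then $\|(\Psi^n_\sigma-m_n)^-\|_{L^2}\le C_T$. In particular $a(1)$ is finite, and hence so is $a(T)$.

Let $y>0$, let $\tau$ be optimal for $a_n(T,y)$, and let $E=\{\Psi^n_\tau-m_n\le-y\}$. By Lemma \ref{max}(a), $a_n(T,y)\le C-y\P(E)$, so $\limsup_n\P(E)\le C_T/y$. Stopping at $\tau$ outside $E$ and at $\sigma$ on $E$ earns at least $m_n+a_n(T,y)-C_T\P(E)^{1/2}$. Let $n\to\infty$, then $y\to\infty$, and then $T\uparrow1$. This proves the claim with $a_*=a(1)$.
\end{proof}

\section{Obstacle problem for the planar heat equation: renormalised solution via RBSDEs}

Let $O\subset\R^2$ be a bounded smooth domain containing the origin, and let $\Delta_O$ be its Dirichlet Laplacian. Put $H=H^{-1}(O)$, $\Xi=L^2(\R^2)$ and $Gf=\sqrt{8\pi}\,f|_O$. We consider the state equation
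\begin{equation}\label{spde}
dX^{s,x}_t=\Delta_OX^{s,x}_t\,dt+F(X^{s,x}_t)\,dt+G\,dW_t,\qquad X^{s,x}_s=x\in H,
\end{equation}
with transition semigroup $P_{s,t}$ and formal generator $\mathcal L$.

\begin{hypothesis}\label{hm}
The map $F:H\to L^2(O)$ is bounded and Lipschitz. The functions $\phi,h:H\to\R$ are locally Lipschitz, with constants of polynomial growth. The function $\psi(t,x,y,z)$ is Borel and uniformly Lipschitz in $(y,z)$, the function $\psi(\cdot,0,0,0)$ is bounded, and for some $m\ge0$
\[
|\psi(t,x,y,z)-\psi(t,x',y,z)|\le C|x-x'|(1+|x|+|x'|)^m(1+|z|).
\]
\end{hypothesis}

Let $\rho_n$ be as in the second example of Section 2, with $n$ so large that its support lies in $O$. Put $h_n(x)=\langle x,\rho_n\rangle-m_n+h(x)$. The results of \cite[Section 3]{FMT} apply to the obstacle problem
\begin{equation}\label{obs}
\left\{\begin{array}{l}
\min\big(u_n-h_n,\ -\partial_tu_n-\mathcal Lu_n-\psi(t,x,u_n,\nabla u_nG)\big)=0,\\[2pt]
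u_n(T,\cdot)=\phi\vee h_n .
\end{array}\right.
\end{equation}
They show that \eqref{obs} has a minimal mild supersolution $u_n$, with a generalized directional gradient $\zeta_n$. Moreover $u_n(t,X^{s,x}_t)$ and $\zeta_n(t,X^{s,x}_t)$ are the first two components of the solution of the reflected BSDE with obstacle $h_n(X^{s,x}_t)$. The Lipschitz constants of $h_n$ diverge, so the estimates of \cite{FMT} give no control as $n\to\infty$.

Let $x\in C_0(O)$, the space of continuous functions vanishing at the boundary. Then
\begin{equation}\label{dec}
\langle X^{s,x}_t,\rho_n\rangle=\int_s^t\kappa_n(t-r)\,dW_r+\langle V_t,\rho_n\rangle,
\end{equation}
where
\[
V_t=e^{(t-s)\Delta_O}x+\int_s^te^{(t-r)\Delta_O}F(X^{s,x}_r)\,dr+\sqrt{8\pi}\int_s^t\big(e^{(t-r)\Delta_O}\one_O-e^{(t-r)\Delta}\big)\,dW_r .
\]
On the product of $[s,T]$ and a small closed ball around the origin, $V$ is continuous and has a square integrable supremum. For the drift term this follows from $\|e^{t\Delta_O}\|_{L^2\to C_0}\le Ct^{-1/2}$. For the last term it follows because the difference of the two heat kernels is smooth up to time zero at interior points, as a function with values in $L^2(\R^2)$.

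Let $\mu^s$ be the chaos of Proposition \ref{chaos} built on the increments of $W$ after time $s$. We define
\[
\mu^{s,x}(dt)=e^{\gamma V_t(0)}\mu^s(dt).
\]
This is the critical chaos of the distribution $t\mapsto X^{s,x}_t(0)$, and it does not depend on $\rho$. We denote by $\mathcal N$ the Gaussian invariant measure of \eqref{spde} with $F=0$.

\begin{theorem}\label{pde}
Assume Hypothesis \ref{hm}. For every $s<T$ and $x\in C_0(O)$, the limit $u(s,x)=\lim_nu_n(s,x)$ exists. For $t\in(0,T]$, the functions $u_n(t,\cdot)$ converge in $\mathcal N$-measure, and we denote their limit by $u(t,\cdot)$ as well. The gradients $\zeta_n$ converge in $dt\otimes\mathcal N$-measure to a function $\zeta$.

For such $s$ and $x$, the process $u(t,X^{s,x}_t)$ has a continuous modification $Y$, and for $s<t\le T$
\begin{equation}\label{mild}
\begin{split}
u(s,x)={}&P_{s,t}[u(t,\cdot)](x)+\int_s^tP_{s,r}\big[\psi(r,\cdot,u(r,\cdot),\zeta(r,\cdot))\big](x)\,dr\\
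&+c_*\,\E\int_s^te^{\gamma(h(X^{s,x}_r)-Y_r)}\,\mu^{s,x}(dr).
\end{split}
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{dec}, Theorem \ref{main} applies on $[s,T]$ with $h^n_t=\langle V_t,\rho_n\rangle+h(X^{s,x}_t)$. These processes converge in $\mathcal S^2$ to $V_t(0)+h(X^{s,x}_t)$. Therefore $u_n(t,X^{s,x}_t)\to Y_t$ and $\zeta_n(\cdot,X^{s,x})\to Z$, where $(Y,Z)$ is the unique solution of
\begin{equation}\label{mark}
\left\{\begin{array}{l}
-dY_t=\psi(t,X^{s,x}_t,Y_t,Z_t)\,dt+c_*e^{\gamma(h(X^{s,x}_t)-Y_t)}\mu^{s,x}(dt)-Z_t\,dW_t,\\[2pt]
Y_T=\phi(X^{s,x}_T).
\end{array}\right.
\end{equation}
In particular $u_n(s,x)\to Y_s$.

For $t>s$, the law of $X^{s,x}_t$ is equivalent to $\mathcal N$. When $F=0$ this is the Feldman--H\'ajek theorem, and the general case follows from Girsanov's theorem. Taking $s=0$, we see that $u_n(t,\cdot)$ and $\zeta_n$ are Cauchy in measure. Since $\mathcal N(C_0(O))=0$, the two definitions of $u$ are compatible. The equivalence of laws then gives $Y_t=u(t,X^{s,x}_t)$ and $Z=\zeta(\cdot,X^{s,x})$ for every $s$ and $x$ as in the statement. Taking expectations in \eqref{mark} yields \eqref{mild}.
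\end{proof}

\begin{remark}
The convergence of the reflected BSDEs uses the state equation only through \eqref{dec}. It holds whenever the solution is the stochastic convolution plus a continuous remainder with square integrable supremum near the observation point. Decompositions of this kind are the basis of the method of \cite{DPD} for singular equations in the plane.
\end{remark}

\section{The optimal control-stopping problem}

We keep the setting of Section 3. Fix $s<T$ and $x\in C_0(O)$, and write $X=X^{s,x}$ and $\mu=\mu^{s,x}$. Let $U$ be a compact metric space. Let $R:H\times U\to\Xi$ and $l:[0,T]\times H\times U\to\R$ be bounded, continuous and uniformly Lipschitz in $x$. The Hamiltonian
\[
\psi(t,x,z)=\max_{\alpha\in U}\{zR(x,\alpha)+l(t,x,\alpha)\}
\]
satisfies Hypothesis \ref{hm} and admits a measurable maximiser $\widehat\alpha(t,x,z)$.

A control is a predictable $U$-valued process $\alpha$. Let $\P^\alpha$ be the Girsanov probability under which $W^\alpha=W-\int_s^\cdot R(X_t,\alpha_t)\,dt$ is a Wiener process. Under $\P^\alpha$, the state equation has the additional drift $GR(X_t,\alpha_t)$. For a stopping time $\tau\in[s,T]$, let
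\[
J_n(\tau,\alpha)=\E^\alpha\Big[\int_s^\tau l(t,X_t,\alpha_t)\,dt+h_n(X_\tau)\one_{\{\tau<T\}}+(\phi\vee h_n)(X_T)\one_{\{\tau=T\}}\Big].
\]
By the verification argument of \cite[Section 4]{FMT}, $\sup_{\tau,\alpha}J_n(\tau,\alpha)=u_n(s,x)$.

In the limit problem one chooses a rate of stopping with respect to the clock $\mu$. An \emph{admissible rate} is a nonnegative predictable process $\lambda$ such that $\int_s^T\lambda_t(1+|\log\lambda_t|)\,\mu(dt)<\infty$ almost surely, with $0\log0=0$. Put $D_t=\exp(-\int_s^t\lambda\,d\mu)$ and
\begin{align*}
J(\lambda,\alpha)=\E^\alpha\Big[&\int_s^TD_t\,l(t,X_t,\alpha_t)\,dt+D_T\,\phi(X_T)\\
&+\int_s^TD_t\lambda_t\Big(h(X_t)+\frac1\gamma\Big(1-\log\frac{\lambda_t}{\gamma c_*}\Big)\Big)\mu(dt)\Big].
\end{align*}

\begin{theorem}
Let $(Y,Z)$ solve \eqref{mark}. The functional $J$ is well defined with values in $[-\infty,\infty)$, and
\[
\lim_{n\to\infty}\sup_{\tau,\alpha}J_n(\tau,\alpha)=u(s,x)=\max_{\lambda,\alpha}J(\lambda,\alpha).
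\]
The maximum is attained at
\[
\lambda^*_t=\gamma c_*\,e^{\gamma(h(X_t)-Y_t)},\qquad\alpha^*_t=\widehat\alpha(t,X_t,Z_t).
\]
The control $\alpha^*$ is also asymptotically optimal for the regularised problems, in the sense that $\sup_\tau J_n(\tau,\alpha^*)\to u(s,x)$.
\end{theorem}

\begin{proof}
The first equality is contained in Theorem \ref{pde}. It\^o's formula for $D_tY_t$ gives
\begin{align*}
Y_s+\int_s^TD_tZ_t\,dW^\alpha_t={}&D_T\phi(X_T)+\int_s^TD_t\big(\psi(t,X_t,Z_t)-Z_tR(X_t,\alpha_t)\big)\,dt\\
&+\int_s^TD_t\big(\lambda_tY_t+c_*e^{\gamma(h(X_t)-Y_t)}\big)\,\mu(dt).
\end{align*}
The stochastic integral is a $\P^\alpha$-martingale, since $Z\in\mathcal H^2$ and $d\P^\alpha/d\P\in L^2$. We have $\psi-ZR\ge l$. For $w\in\R$ and $\lambda\ge0$ we also have
\[
c_*e^{\gamma w}\ge\lambda w+\frac\lambda\gamma\Big(1-\log\frac\lambda{\gamma c_*}\Big),
\]
with equality exactly when $\lambda=\gamma c_*e^{\gamma w}$. Take $w=h(X_t)-Y_t$. The random variable in the definition of $J$ is then at most the integrable variable $Y_s+\int_s^TD_tZ_t\,dW^\alpha_t$, with equality for $(\lambda^*,\alpha^*)$. Taking expectations proves the second equality and the optimality of $(\lambda^*,\alpha^*)$.

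Finally, $\sup_\tau J_n(\tau,\alpha^*)$ is the initial value of the reflected BSDE with the linear generator $zR(X_t,\alpha^*_t)+l(t,X_t,\alpha^*_t)$. The pair $(Y,Z)$ solves the corresponding limit equation, so Theorem \ref{main} gives the last assertion.
\end{proof}

\end{document}
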